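\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Low-energy states of gapped spin chains]{Low-energy states of gapped quantum spin chains: counting, entanglement and classical simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary translation invariant, finite range spin chain which has exactly one translation invariant ground state, with a gap $\gamma>0$ above it. We show that a chain of length $n$ has at most $n^{(E+C)/\gamma+o(1)}$ eigenvalues within $E$ of its lowest one. Polynomial bounds of this kind have been used as a hypothesis in work on area laws and tensor network algorithms. We also prove the Arrhenius law with activation energy exactly $\gamma$, and find that the maximal entanglement of $n$ consecutive spins at mean energy $E$ is $(E/\gamma+o(1))\log n$.

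For the dynamics, we show that entanglement grows at most logarithmically in time after a local quench, and that zero temperature spectral functions in a bounded frequency window can be computed classically in time polynomial in the inverse resolution and the inverse error. No frustration-freeness, conservation law or small parameter is assumed. The results apply, in particular, to the spin-one Heisenberg antiferromagnet.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Ground states of gapped spin chains are well understood. They obey an area law \cite{H07a}, can be computed in polynomial time \cite{LVV}, and can be mapped to product states by quasi-local transformations \cite{DFC}. Much less is known about the states at a fixed energy $E$ above the ground state, which govern scattering experiments and the response to local perturbations. The quasiparticle picture suggests that such a state contains at most $E/\gamma$ particles, where $\gamma$ is the gap. A chain of length $n$ should then have roughly $n^{E/\gamma}$ of these states, and its thermal entropy should be of order $e^{-\gamma/T}$ per site.

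These expectations have repeatedly served as hypotheses. A bound on the density of low-energy states is assumed in \cite{H07b,Mas,MSVC} to derive entanglement bounds and tensor network approximations. Arad, Landau, Vazirani and Vidick \cite{ALVV} assume that there are polynomially many states below a fixed energy, and then find them in time $n^{O(\log n)}$. Brand\~ao and Cramer \cite{BC} start from an exponentially small specific heat. From a hypothesis of the same type, Garratt and Abanin \cite{GA} recently obtained entanglement bounds proportional to $(E/\gamma)\log n$, for which they give a heuristic quasiparticle explanation. Whether a gap implies these hypotheses is not decided in those works.

Unconditional results exist in special situations. For the ferromagnetic XXZ chain, logarithmic entanglement bounds were proven in the droplet spectrum by Beaud and Warzel \cite{BW} and at all fixed energies by Abdul-Rahman, Fischbacher and Stolz \cite{AFS}. These proofs use a conserved particle number and the explicit form of the Hamiltonian. For general gapped systems, eigenstates in an isolated band are known to be created by nearly local operators \cite{Hae}, but this does not reach the scattering continuum. As for the dynamics, the general bounds that we know allow the entanglement to grow linearly in time \cite{EO}, and the corresponding simulation cost is exponential in time \cite{Osb}.

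Here we prove the polynomial bound on the density of states for every translation invariant gapped chain without coexisting ground states. We obtain the sharp constant in this bound, in the Arrhenius law and in the entanglement bound. We then show that the low-energy dynamics of such a chain can be simulated classically in polynomial time.

\subsection{Model and Results}\label{sec:results}

Let $\cA$ be the quasi-local algebra of a chain of $d$-dimensional spins on $\Z$, with $d\ge2$. We write $\cA_I$ for the observables supported in $I$, and $A_x$ for the translate of $A$ by $x$. Fix a self-adjoint $h\in\cA_{\{0,1\}}$ and set
\[
H_\Lambda=\sum_{x:\,x,x+1\in\Lambda}h_x
\]
for finite intervals $\Lambda$. Finite range interactions take this form after grouping sites. Let $\tau_t$ be the infinite volume dynamics. Adding a constant to $h$, we arrange that the minimum of $\varphi(h)$ over translation invariant states $\varphi$ is $0$. The minimizers are the translation invariant ground states \cite{BR}. We make two assumptions.

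\begin{itemize}
\item[(A1)] There is exactly one minimizer $\omega$.
\item[(A2)] In the GNS representation $(\cH,\pi,\Omega)$ of $\omega$, the Hamiltonian $H\ge0$, normalized by $H\Omega=0$, has kernel $\C\Omega$, and $\gamma:=\inf(\operatorname{spec}H\setminus\{0\})>0$.
\end{itemize}

By (A2), $\omega$ is pure. Examples include the AKLT chain and the paramagnetic phase of the transverse field Ising chain. For the spin-one Heisenberg antiferromagnet both assumptions are proven in \cite[Theorem 1.1]{Tas}, which builds on the proof of the Haldane gap in \cite{OAI}. Throughout, $C$ and $c$ are positive constants which depend only on $h$ unless stated otherwise and may change from line to line.

Let $\nu_\Lambda(E)$ be the number of eigenvalues of $H_\Lambda$, with multiplicity, which exceed the lowest one by at most $E$. Let
\[
p(\beta)=\lim_{|\Lambda|\to\infty}\frac{1}{|\Lambda|}\log\Tr e^{-\beta H_\Lambda},\qquad u(\beta)=-p'(\beta),\qquad s(\beta)=p(\beta)+\beta u(\beta)
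\]
be the pressure, the energy density and the entropy density. The function $p$ is convex, and it is differentiable by \cite{Ara}.

\begin{thm}\label{thm:count}
For every interval $\Lambda$ of $n\ge2$ sites and every $E\ge0$,
\begin{equation}\label{eq:dos}
\log\nu_\Lambda(E)\le\frac{E+C}{\gamma}\Big(\log n+C\sqrt{\log n}\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:arrh}
\lim_{\beta\to\infty}\frac{\log p(\beta)}{\beta}=\lim_{\beta\to\infty}\frac{\log u(\beta)}{\beta}=\lim_{\beta\to\infty}\frac{\log s(\beta)}{\beta}=-\gamma.
\end{equation}
\end{thm}

In particular, the low density hypothesis of \cite{ALVV} holds in every fixed energy window.

We write $S_I(\varphi)$ for the von Neumann entropy of the restriction of a state $\varphi$ to a finite set $I$. For a unit vector $\psi\in\cH$, the quantity $S_I(\psi)$ is the entanglement between $I$ and its complement.

\begin{thm}\label{thm:ent}
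If $\|\psi\|=1$ and $\langle\psi,H\psi\rangle\le E$, then for every interval $\Lambda$ of $n\ge2$ sites
\begin{equation}\label{eq:ent}
S_\Lambda(\psi)\le\frac E\gamma\Big(\log n+C\sqrt{\log n}\Big)+C.
\end{equation}
The leading term is optimal. For every $E>0$, with the supremum over the same vectors,
\begin{equation}\label{eq:sharp}
\lim_{n\to\infty}\frac{\sup_\psi S_{[1,n]}(\psi)}{\log n}=\frac E\gamma.
\end{equation}
\end{thm}

\begin{cor}\label{cor:quench}
Let $A$ and $V=V^*$ be local observables with $\|A\Omega\|=1$. Set $\psi_t=e^{-it(H+V)}A\Omega$ and $E=\langle A\Omega,HA\Omega\rangle+2\|V\|$. There is $C'=C'(h,A,V)$ such that, for all $t\ge2$ and all finite intervals $I$,
\[
S_I(\psi_t)\le\frac E\gamma\log t+C'\sqrt{\log t}.
\]
\end{cor}

Our last result concerns the spectral measure of $H$ between two local excitations. Its Fourier transform in the position $x$ is the dynamical structure factor.

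\begin{thm}\label{thm:alg}
Fix $E>0$ and local observables $A,A'$, and let the matrix elements of $h,A,A'$ be algebraic numbers. There is a deterministic classical algorithm with the following property. Its input consists of $x\in\Z$, $\varepsilon\in(0,1)$ and a piecewise linear function $F:[0,\infty)\to\C$ with rational data, where $|F|\le1$, $F=0$ on $[E,\infty)$, and $F$ has Lipschitz constant $L$. It returns
\[
\langle A'_x\Omega,F(H)A\Omega\rangle
\]
up to an error $\varepsilon$, in time polynomial in $|x|$, $L$, $1/\varepsilon$ and the length of the input.

Consequently, for each fixed $\varepsilon>0$, the correlation function $\omega(A_x'^*\tau_t(A))$ can be computed up to an error $\varepsilon$ in time polynomial in $|x|+|t|$.
\end{thm}

We add some remarks on the scope of these results.

\begin{enumerate}
\item A gap alone is not enough. Take $d=3$, $\cN=1-|0\rangle\langle0|$ and $h=\cN\otimes(1-\cN)+(1-\cN)\otimes\cN$. The product of the states $\vac$ is a ground state satisfying (A2) with $\gamma=2$. However, $H_\Lambda$ has more than $2^n$ zero modes. A droplet of non-zero spins on $[1,2n]$ has energy $2$ and can have entanglement $n\log2$ between its halves. Assumption (A1) rules out such droplets. It also rules out broken symmetries, so our results do not contain those of \cite{BW,AFS}.

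\item The constants come partly from a compactness argument, and the degree of the polynomial in Theorem~\ref{thm:alg} depends on $h$ and $E$. For the full correlation function we do not obtain a polynomial dependence on $1/\varepsilon$.

\item We do not claim that the growth allowed by Corollary~\ref{cor:quench} is attained by a fixed quench. Also, \eqref{eq:arrh} controls the integral of the specific heat, rather than its pointwise values.
\end{enumerate}

\subsection{Outline of contents}

In Section~\ref{sec:particles} we rewrite the chain as a system of hard core particles whose number $N$ is not conserved. This rests on the fact that $\omega$ is short-range entangled, which is due to De Roeck, Fraas and Carvalho \cite{DFC}. Appendix~\ref{app} proves the version that we need.

Section~\ref{sec:form} is the center of the argument. We prove the relative form bounds $c_0N\le H\le CN$, and deduce that each occupied block of a long partition costs almost the full gap $\gamma$. The method is a localization of the energy into blocks, in the spirit of the IMS formula and of Knabe's argument \cite{Kna}. The recent preprint \cite{Teu}, which we know only by its title, may overlap with this step. Theorems~\ref{thm:count} and \ref{thm:ent} and Corollary~\ref{cor:quench} follow in Section~\ref{sec:entropy}.

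In Section~\ref{sec:CT} we show that low-energy states are exponentially concentrated on configurations with few short clusters. Here we use an idea developed for the XXZ chain in \cite{EKS} and \cite[Section 3]{AFS}: a Combes--Thomas bound is uniform in the particle number if the hopping is controlled by a relative form bound. The decay of spectral projections away from few-cluster configurations was obtained for that model in \cite{BW,AFS}. Theorem~\ref{thm:alg} is proven in Section~\ref{sec:alg}.

We freely use Lieb--Robinson bounds \cite{BR} in the following form. Let $I^r$ be the $r$-neighborhood of an interval $I$. There is $v>0$ such that, for $A\in\cA_I$, the operator $\tau_t(A)$ is within $Ce^{v|t|-r}\|A\|$ of its evolution under $H_{I^r}$. Integration in time gives the corresponding localization of the cocycle $e^{-it(H+V)}e^{itH}$ for local $V$.

\section{Hard core particle formulation of a gapped chain}\label{sec:particles}

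\subsection{Mapping the ground state to a product state}

Fix a basis $|0\rangle,\dots,|d-1\rangle$ of $\C^d$, and let $\sigma$ be the product of the states $\vac$. We set
\[
\cN_x=1-|0\rangle\langle0|_x,\qquad N_I=\sum_{x\in I}\cN_x,\qquad Q_I=1-\prod_{x\in I}(1-\cN_x),
\]
so that $Q_I\le N_I$. Let $\E_I:\cA\to\cA_I$ be the partial expectation in $\sigma$ over the sites outside $I$. It is a positive contraction which preserves $\sigma$.

\begin{prop}\label{prop:frame}
There is an automorphism $\alpha$ of $\cA$ with $\omega\circ\alpha=\sigma$ such that, for all finite intervals $I$:
\begin{itemize}
\item[(i)] $\dist(\alpha^{\pm1}(A),\cA_{I^r})\le C|I|e^{-cr}\|A\|$ for all $A\in\cA_I$ and $r\ge0$;
\item[(ii)] $|S_I(\varphi\circ\alpha)-S_I(\varphi)|\le C$ for all states $\varphi$.
\end{itemize}
\end{prop}

We write $\hat\varphi=\varphi\circ\alpha$. The representation $\pi\circ\alpha$ is the GNS representation of $\sigma$. It identifies $\cH$ with a space whose orthonormal basis is labeled by the finitely supported configurations $\Z\to\{0,\dots,d-1\}$, with $\Omega=\vac$. Let $\mathcal D$ be the span of this basis. The operators $\cN_x$, $Q_I$, $N=\sum_x\cN_x$, and the operators $\Phi_J$ and $K_B$ below, always act on $\cH$ through $\pi\circ\alpha$. A physical observable $A$ acts in this picture as $\alpha^{-1}(A)$.

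\subsection{Normal ordering}

The letter $J$ denotes finite intervals. We write $J\sim\partial\Lambda$ if $J$ meets both $\Lambda$ and its complement.

\begin{lemma}\label{lem:normal}
There are self-adjoint $\Phi_J\in\cA_J$ with $\Phi_J=Q_J\Phi_JQ_J$ and $\|\Phi_J\|\le Ce^{-c|J|}$ such that $\mathcal D\subset\operatorname{Dom}H$ and $H=\sum_J\Phi_J$ on $\mathcal D$. For every finite interval $\Lambda$,
\begin{equation}\label{eq:bdry}
\alpha^{-1}(H_\Lambda)=\sum_{J\subset\Lambda}\Phi_J+\sum_{J\sim\partial\Lambda}\Xi_{J,\Lambda},\qquad \Xi_{J,\Lambda}\in\cA_J,\quad\|\Xi_{J,\Lambda}\|\le Ce^{-c|J|}.
\end{equation}
\end{lemma}

\begin{proof}
For $J=[x-r,x+1+r]$ let $\Theta_J=(\E_J-\E_{[x-r+1,x+r]})(\alpha^{-1}(h_x))$, with $\E_\emptyset=\sigma$. Let $\Theta_J=0$ if $|J|$ is odd. Then $\sigma(\Theta_J)=0$ and $\|\Theta_J\|\le Ce^{-c|J|}$. Since $\omega(h)=0$, the $\Theta_J$ with central bond $\{x,x+1\}$ sum to $\alpha^{-1}(h_x)$.

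For local $O$, Proposition~\ref{prop:frame}(i) and the closedness of the generator of $\tau_t$ show that $\alpha(O)$ is in its domain. Thus
\begin{equation}\label{eq:gen}
HO\vac=\sum_J[\Theta_J,O]\vac,\qquad\text{and hence}\qquad\sum_J\sigma([\Theta_J,O])=0.
\end{equation}

Decompose $\Theta_J\vac=\sum_{J'\subset J}v_{J,J'}$, where $v_{J,J'}$ is the component on configurations whose occupied sites have convex hull $J'$. We regard $v_{J,J'}$ as a vector of the spins in $J'$. Apply the second identity in \eqref{eq:gen} to $O=|w\rangle\langle0|\in\cA_{J'}$, where both endpoints of $J'$ are occupied in $w$. This gives $\sum_{J\supset J'}v_{J,J'}=0$. Therefore the operators
\[
T_{J,J'}=|v_{J,J'}\rangle\langle0|+|0\rangle\langle v_{J,J'}|\in\cA_{J'}
\]
satisfy $\sum_{J\supset J'}T_{J,J'}=0$ for each $J'$.

Define $\Phi_J=\Theta_J-\sum_{J'\subset J}T_{J,J'}$. Then $\Phi_J\vac=0$, so $\Phi_J=Q_J\Phi_JQ_J$, and $\|\Phi_J\|\le(1+|J|^2)\|\Theta_J\|$. The sums in \eqref{eq:gen} converge absolutely, so we may replace $\Theta_J$ by $\Phi_J$ there. This proves $H=\sum_J\Phi_J$ on $\mathcal D$. Finally, \eqref{eq:bdry} holds with $\Xi_{J,\Lambda}=\Theta_J-\sum_{J'\subset J\cap\Lambda}T_{J,J'}$, where the term $\Theta_J$ is omitted unless the central bond of $J$ lies in $\Lambda$.
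\end{proof}

For a finite interval $B$, let $K_B=\sum_J\E_B(\Phi_J)\in\cA_B$. This is the compression of $H$ to the configurations supported in $B$. From (A2), \eqref{eq:bdry} and $\E_B(Q_J)=Q_{J\cap B}$ we get
\begin{gather}
K_B\vac=0,\qquad K_B\ge\gamma Q_B,\qquad\|\alpha^{-1}(H_B)-K_B\|\le C,\label{eq:KB}\\
\pm\Phi_J\le\|\Phi_J\|N_J,\qquad\pm\E_B(\Phi_J)\le\|\Phi_J\|N_{J\cap B}.\label{eq:rel}
\end{gather}

\section{Relative form bounds}\label{sec:form}

We first use (A1) to show that a positive density of particles costs a positive energy density.

\begin{lemma}\label{lem:density}
For each $\delta>0$ there is $C_\delta$ such that $N_B\le(\delta|B|+C_\delta)K_B$ for all finite intervals $B$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:frame}(i), the operators $\alpha(\cN_x)$, translated back to the origin, form a precompact subset of $\cA$. They are positive and have expectation zero in $\omega$. Let $q$ be the sum of a finite $\delta$-net chosen from this set. Then $\omega(q)=0$ and $\alpha(\cN_x)\le\delta+q_x$ for all $x$.

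Note that $H_B\ge-\|h\|$. Otherwise, tiling $\Z$ with ground states of $H_B$ and averaging over translations would give a negative energy density. We claim that there is $j$ such that, for all $B$,
\begin{equation}\label{eq:cpt}
\sum_{x\in B}q_x\le\delta|B|+j\,(H_B+\|h\|+1).
\end{equation}
If not, then for each $j$ there are an interval $B_j$ and a state $\varphi_j$ violating \eqref{eq:cpt}. It follows that $|B_j|\ge j/\|q\|$ and $\varphi_j(H_{B_j})\le\|q\||B_j|/j$. Average $\varphi_j$ over the translations by $x\in B_j$ and take a weak-$*$ limit point $\varphi$. It is translation invariant, with $\varphi(h)\le0$ and $\varphi(q)\ge\delta$. This contradicts (A1).

Applying $\alpha^{-1}$ to \eqref{eq:cpt} and using \eqref{eq:KB}, we find $N_B\le2\delta|B|+C_\delta(K_B+1)$. Multiply by $Q_B$ on both sides. This leaves $N_B$ and $K_B$ unchanged, so
\[
N_B\le(2\delta|B|+C_\delta)Q_B+C_\delta K_B.
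\]
Now use $Q_B\le K_B/\gamma$ and rename $\delta$ and $C_\delta$.
\end{proof}

Let $\mathcal B_\ell=\ell^{-1}\sum_{|B|=\ell}Q_B$. This is the number of occupied blocks, averaged over the $\ell$ partitions of $\Z$ into blocks of length $\ell$.

\begin{prop}\label{prop:form}
The operators $H$ and $N$ have the same form domain. There is $c_0>0$ such that, as forms,
\begin{equation}\label{eq:form}
c_0N\le H\le CN,\qquad\text{and}\qquad\gamma\,\mathcal B_\ell\le\Big(1+\frac C\ell\Big)H\quad\text{for all }\ell\ge1.
\end{equation}
\end{prop}

\begin{proof}
We first work on $\mathcal D$. The bound $H\le CN$ follows from \eqref{eq:rel}. Let $\mathcal P$ be a partition into blocks, and call $J$ cut if it is not contained in a block. Then
\[
H-\sum_{B\in\mathcal P}K_B=\sum_{J\text{ cut}}\Big(\Phi_J-\sum_{B\in\mathcal P}\E_B(\Phi_J)\Big),
\]
and so, by \eqref{eq:rel},
\begin{equation}\label{eq:cut}
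\pm\Big(H-\sum_{B\in\mathcal P}K_B\Big)\le2\sum_{J\text{ cut}}\|\Phi_J\|N_J.
\end{equation}
A given $J$ is cut by at most $|J|$ of the $\ell$ partitions into blocks of length $\ell$. Set $K^{(\ell)}=\ell^{-1}\sum_{|B|=\ell}K_B$. Averaging \eqref{eq:cut} gives
\begin{equation}\label{eq:ims}
\pm(H-K^{(\ell)})\le\frac b\ell N,
\end{equation}
with $b>0$ independent of $\ell$.

Take $\delta=1/(4b)$ in Lemma~\ref{lem:density}, and fix $\ell_0$ with $C_\delta\le\delta\ell_0$. Then $K^{(\ell_0)}\ge(2b/\ell_0)N$. By \eqref{eq:ims}, $H\ge c_0N$ with $c_0=b/\ell_0$. Inserting this back into \eqref{eq:ims} gives, for every $\ell$,
\[
\gamma\mathcal B_\ell\le K^{(\ell)}\le\Big(1+\frac b{c_0\ell}\Big)H.
\]

Since $\mathcal D$ is a form core for $N$, all these bounds extend to the form domain of $N$. That domain contains the vectors $A\Omega$ with $A$ local, by Proposition~\ref{prop:frame}(i). These vectors form a core for $H$, so the two form domains coincide.
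\end{proof}

The next lemma shows that the factor $\gamma$ in \eqref{eq:form} is optimal.

\begin{lemma}\label{lem:gas}
For every $\eta>0$ there are a partition $\mathcal P$ into blocks $(j\ell,(j+1)\ell]$ and unit vectors $\xi_B\perp\vac$ of the spins in $B\in\mathcal P$ with the following property. On the span of the products with $\xi_B$ in finitely many blocks and $\vac$ elsewhere, the form of $H$ satisfies
\[
H\le(\gamma+\eta)\sum_{B\in\mathcal P}Q_B.
\]
\end{lemma}

\begin{proof}
Choose a local $A$ with $\omega(A)=0$, $\|A\Omega\|=1$ and $\langle A\Omega,HA\Omega\rangle\le\gamma+\eta/4$. All vectors $A_x\Omega$ have the same energy. By Proposition~\ref{prop:frame}(i), the vectors $\E_{[x-r,x+r]}(\alpha^{-1}(A_x))\vac$ converge to $A_x\Omega$ in the form norm of $N$ as $r\to\infty$, uniformly in $x$. They are orthogonal to $\vac$. Hence, for some $r$ and every $x$, there is a unit vector orthogonal to $\vac$, supported in $[x-r,x+r]$, with energy at most $\gamma+\eta/2$.

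Let $\xi_B$ be this vector for the midpoint $x$ of $B$. On the span in question, $\sum_BK_B\le(\gamma+\eta/2)\sum_BQ_B$. Only sites within distance $r$ of a midpoint are occupied, so the right side of \eqref{eq:cut} is at most $C(2r+1)e^{-c(\ell/2-r)}\sum_BQ_B$. It remains to take $\ell$ large.
\end{proof}

\section{Counting and entanglement bounds}\label{sec:entropy}

\subsection{Upper bounds}

For any state $\hat\varphi$, any set $B$ of at most $\ell$ sites and any $\lambda\ge0$, the Gibbs variational principle gives
\[
S_B(\hat\varphi)\le\lambda\hat\varphi(Q_B)+\log\Tr e^{-\lambda Q_B}\le\lambda\hat\varphi(Q_B)+d^\ell e^{-\lambda}.
\]
Let $|\Lambda|=n$. Apply this to the intersections of $\Lambda$ with the blocks of a partition, use subadditivity, and average over partitions. We obtain
\begin{equation}\label{eq:gibbs}
S_\Lambda(\hat\varphi)\le\lambda\,\hat\varphi\Big(\frac1\ell\sum_{|B|=\ell}Q_{B\cap\Lambda}\Big)+nd^\ell e^{-\lambda}.
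\end{equation}
The operator in parentheses is bounded by $\mathcal B_\ell$. It is also the compression of $\mathcal B_\ell$ to the configurations in $\Lambda$, and so is bounded by $\gamma^{-1}(1+C/\ell)K_\Lambda$. Propositions~\ref{prop:frame}(ii) and \ref{prop:form} and \eqref{eq:KB} now yield
\begin{equation}\label{eq:master}
S_\Lambda(\varphi)\le C+\frac\lambda\gamma\Big(1+\frac C\ell\Big)\mathcal E+nd^\ell e^{-\lambda}.
\end{equation}
Here we may take $\mathcal E=\varphi(H_\Lambda)+C$ for an arbitrary state, or $\mathcal E=\langle\psi,H\psi\rangle$ for a vector state.

Choose $\ell=\lceil\sqrt{\log n}\rceil$ and $\lambda=\log n+\ell\log d$. For vector states, \eqref{eq:master} becomes \eqref{eq:ent}. To prove \eqref{eq:dos}, take a state $\varphi$ whose restriction to $\Lambda$ is maximally mixed on the eigenvectors counted by $\nu_\Lambda(E)$. Then $S_\Lambda(\varphi)=\log\nu_\Lambda(E)$. The lowest eigenvalue of $H_\Lambda$ is at most $\omega(H_\Lambda)=0$, so $\varphi(H_\Lambda)\le E$. This gives \eqref{eq:dos}.

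\subsection{The Arrhenius law}

Let $\varphi$ restrict to the Gibbs state of $H_\Lambda$, and take $\lambda=\beta\gamma/(1+C/\ell)$ in \eqref{eq:master}. Since $\log\Tr e^{-\beta H_\Lambda}=S_\Lambda(\varphi)-\beta\varphi(H_\Lambda)$, letting $n\to\infty$ gives
\[
p(\beta)\le d^\ell e^{-\beta\gamma/(1+C/\ell)}\qquad\text{for every }\ell.
\]

For the lower bound use the blocks of Lemma~\ref{lem:gas} and $\Lambda=[1,m\ell]$. Let $\hat\varphi$ have each block of $\Lambda$ independently in the state $\xi_B$ with probability $w$, and in $\vac$ otherwise. Then
\[
\varphi(H_\Lambda)\le(\gamma+\eta)wm+C,\qquad S_\Lambda(\varphi)\ge mh_2(w)-C,
\]
where $h_2$ is the binary entropy. The variational principle, optimized over $w$, gives
\[
p(\beta)\ge\ell^{-1}\log\big(1+e^{-\beta(\gamma+\eta)}\big).
\]
The two bounds prove \eqref{eq:arrh} for $p$. By convexity,
\[
\frac{p(\beta)-p((1+\eta)\beta)}{\eta\beta}\le u(\beta)\le p(\beta-1)
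\]
for $\beta>1$. Since $p((1+\eta)\beta)/p(\beta)\to0$, the statements for $u$ and $s$ follow. This completes the proof of Theorem~\ref{thm:count}.\qed

\subsection{The optimal entanglement}

Again use Lemma~\ref{lem:gas}. The interval $[1,n]$ contains $m=\lfloor n/\ell\rfloor$ blocks. Fix $k$ so large that $w=E/((k+1)(\gamma+\eta))\le1$. To the $k$-element sets $Y$ of these blocks assign distinct blocks $B(Y)$ outside $[1,n]$, and let
\[
\psi=\sqrt{1-w}\,\vac+\sqrt w\binom mk^{-1/2}\sum_Y\xi_{B(Y)}\otimes\bigotimes_{B\in Y}\xi_B,
\]
with all other spins in $\vac$. Then $\langle\psi,H\psi\rangle\le E$. In the particle picture, the reduced state on $[1,n]$ has the eigenvalue $w/\binom mk$ with multiplicity at least $\binom mk$. By Proposition~\ref{prop:frame}(ii), $S_{[1,n]}(\psi)\ge w\log\binom mk-C$. Hence the lower limit in \eqref{eq:sharp} is at least
\[
wk=\frac k{k+1}\,\frac E{\gamma+\eta}.
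\]
Letting $k\to\infty$ and $\eta\to0$ completes the proof of Theorem~\ref{thm:ent}.\qed

\subsection{Proof of Corollary~\ref{cor:quench}}

Conservation of $H+V$ gives $\langle\psi_t,H\psi_t\rangle\le E$. Write $\psi_t=O_t\Omega$ with $O_t=e^{-it(H+V)}e^{itH}\tau_{-t}(A)$. By the Lieb--Robinson bound and Proposition~\ref{prop:frame}(i), there is $v'$ such that
\[
w_x:=\langle\psi_t,\cN_x\psi_t\rangle=\|[\alpha(\cN_x),O_t]\Omega\|^2\le C'e^{-c|x|}\qquad\text{for }|x|>v't.
\]
In the particle picture, the entropy of such a site is at most $h_2(w_x)+w_x\log d$. These terms have a sum bounded uniformly in $t$. By subadditivity and Proposition~\ref{prop:frame}(ii),
\[
S_I(\psi_t)\le S_{I\cap[-v't,v't]}(\psi_t)+C'.
\]
Now apply \eqref{eq:ent}.\qed

\section{A Combes--Thomas bound for spectral projections}\label{sec:CT}

For a finite set $X\subset\Z$ and an integer $M\ge1$, let
\[
D_M(X)=\min\Big\{\sum_{i=1}^M(b_i-a_i):\ X\subset\bigcup_{i=1}^M[a_i,b_i]\Big\}.
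\]
Thus $D_M(X)=0$ if $|X|\le M$. We let $D_M$ act on a configuration through its set of occupied sites.

If $X$ and $X'$ agree outside $J$ and both meet $J$, then
\begin{equation}\label{eq:lip}
|D_M(X)-D_M(X')|\le|J|.
\end{equation}
Indeed, one of the intervals covering $X$ meets $J$, and we can enlarge it to contain $J$. Because $\Phi_J=Q_J\Phi_JQ_J$, these are the only transitions that $\Phi_J$ produces.

\begin{prop}\label{prop:CT}
There is $\theta>0$ such that, for all $E>0$, $M\ge4E/c_0$ and $R\ge0$,
\[
\big\|\chi_{(R,\infty)}(D_M)\,\chi_{[0,E]}(H)\big\|\le\sqrt2\,e^{-\theta R}.
\]
\end{prop}

\begin{proof}
Let $G=\exp(\theta\min\{D_M,R\})$. It is bounded and commutes with $N$. Fix the configuration outside $J$. By \eqref{eq:lip}, the restriction of $G$ to $\Ran Q_J$ is then a constant times a multiplication operator with values in $[1,e^{\theta|J|}]$. Hence
\[
\|G\Phi_JG^{-1}-\Phi_J\|\le2(e^{\theta|J|}-1)\|\Phi_J\|,
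\]
and this difference is unchanged by multiplication with $Q_J$ on either side. Sum over $J$ and use \eqref{eq:form}. For small $\theta$ and all $\psi\in\operatorname{Dom}H$,
\begin{equation}\label{eq:agmon}
\operatorname{Re}\langle G^2\psi,H\psi\rangle\ge(c_0-C\theta)\langle G\psi,NG\psi\rangle\ge\frac{c_0}2\langle G\psi,NG\psi\rangle.
\end{equation}
Since $G=1$ where $N\le M$, the right side is at least
\[
\frac{c_0}2M\big(\|G\psi\|^2-\|\psi\|^2\big)\ge2E\big(\|G\psi\|^2-\|\psi\|^2\big).
\]

Let $P=\chi_{[0,E]}(H)$ and $\mu=\|PG^2P\|$. Choose unit vectors $\psi_j\in\Ran P$ with $\|(PG^2P-\mu)\psi_j\|\to0$. Then $\|G\psi_j\|^2\to\mu$. As $H\psi_j\in\Ran P$ and $\|H\psi_j\|\le E$, the left side of \eqref{eq:agmon} is at most $E\mu+o(1)$. Thus $E\mu\ge2E(\mu-1)$, that is, $\|GP\|^2=\mu\le2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

The algorithm never constructs $\alpha$. It only diagonalizes chains of logarithmic length and then does linear algebra in polynomial dimension.

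\subsection{Computing ground state expectations}

\begin{lemma}\label{lem:finite}
Let $\Lambda=[-m,m]$, and let $\varphi$ be a state for which $\varphi(H_\Lambda)$ is within $e^{-m}$ of the lowest eigenvalue of $H_\Lambda$. Then
\[
|\varphi(O)-\omega(O)|\le Ce^{-cm}\|O\|\qquad\text{for all }O\in\cA_{[-m/2,m/2]}.
\]
\end{lemma}

\begin{proof}
Let $w_x=\hat\varphi(\cN_x)$ and $I=[-j,j]$, where $0\le j\le m$. Let $\hat\varphi'$ equal $\hat\varphi$ outside $I$ and $\sigma$ on $I$. By assumption, $(\hat\varphi-\hat\varphi')(\alpha^{-1}(H_\Lambda))\le e^{-m}$. We insert \eqref{eq:bdry} and consider the terms in turn.

Terms with $J\cap I=\emptyset$ cancel. The remaining $\Xi$-terms have $|J|\ge m-j$ and contribute at most $Ce^{-c(m-j)}$ in absolute value. Each $\Phi_J$ with $J\sim\partial I$ contributes at most $2\|\Phi_J\|\hat\varphi(N_J)$ in absolute value. The terms with $J\subset I$ vanish in $\hat\varphi'$, and by \eqref{eq:rel} and \eqref{eq:form},
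\[
\sum_{J\subset I}\Phi_J=K_I-\sum_{J\sim\partial I}\E_I(\Phi_J)\ge c_0N_I-\sum_{J\sim\partial I}\|\Phi_J\|N_J.
\]
Altogether,
\[
c_0\sum_{|x|\le j}w_x\le C\sum_xe^{-c||x|-j|}w_x+Ce^{-c(m-j)}.
\]

Multiply by $e^{-\kappa j}$, where $0<\kappa\le c/2$, and sum over $0\le j\le m$. With $Y=\sum_xe^{-\kappa|x|}w_x$ we get
\[
\frac{c_0}\kappa Y\le CY+C_\kappa\,me^{-\kappa m},
\]
where $C$ is independent of $\kappa$. Fixing $\kappa$ small gives $w_x\le Cme^{-\kappa(m-|x|)}$. So $\hat\varphi$ is exponentially close to $\sigma$ on $[-3m/4,3m/4]$, and the claim follows from Proposition~\ref{prop:frame}(i).
\end{proof}

From now on constants may also depend on $E,A,A'$, and we normalize $\|A\|,\|A'\|\le1$. Let $n\ge|x|+L+C/\varepsilon$ be an integer, with $C$ large. Call an operator \emph{short} if it is given as a matrix on an interval of length $O(\log n)$, located within polynomial distance of the origin, and has polynomially bounded norm.

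By the Lieb--Robinson bound, if $O$ is short and $|t|=O(\log n)$, then a short approximation of $\tau_t(O)$ can be computed in polynomial time to any inverse polynomial accuracy.

The expectation in $\omega$ of a product of boundedly many short operators can be computed in the same sense. To see this, merge factors whose distance is less than a large multiple of $\log n$. The merged factors are still short. By Proposition~\ref{prop:frame}(i), the expectation factorizes over them up to the required error. Each factor is obtained from Lemma~\ref{lem:finite} and translation invariance, using an approximate ground vector of a chain of length $O(\log n)$.

\subsection{Reduction to moments}

Let $f$ be the convolution of $\chi_{[-1,E+1]}$ with a Gaussian probability density of variance $1/(C\log n)$. For large $C$ we have $0\le f\le1$, $f\ge1-n^{-10}$ on $[0,E]$, and $f\le n^{-10}$ on $[E+2,\infty)$. Write $f(\lambda)=\int g(t)e^{it\lambda}dt$, so that $|g(t)|\le Ce^{-ct^2/\log n}$. Then
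\[
\psi:=f(H)A\Omega=\int g(t)\tau_t(A)\Omega\,dt.
\]
Truncating at $|t|=O(\log n)$ and discretizing, we compute a short operator $\tilde A$, supported in an interval around the origin, with $\|\tilde A\Omega-\psi\|\le n^{-10}$ and $\|\tilde A\|\le n$.

Extend $F|_{[0,E+3]}$ to an even function of period $2(E+3)$, and let $t_0=\pi/(E+3)$. Its Fej\'er mean
\[
\tilde F(\lambda)=\sum_{|j|\le n^4}a_je^{ijt_0\lambda}
\]
has computable coefficients $|a_j|\le1$. It satisfies $|\tilde F|\le1$, and $|\tilde F-F|\le Cn^{-2}$ on $[0,E+3]$. Hence $|\tilde Ff-F|\le Cn^{-2}$ on $[0,\infty)$. With $U=e^{it_0H}$, it suffices to compute the moments
\begin{equation}\label{eq:mom}
\langle A'_x\Omega,U^j\psi\rangle,\qquad|j|\le n^4,
\end{equation}
each up to an error $Cn^{-6}$.

\subsection{A variational space of polynomial dimension}

Let $M=\lceil4(E+2)/c_0\rceil$ and $\ell=\lceil C_1\log n\rceil$. Let $\mathcal S$ be the set of products of $M$ operators, each of which is a matrix unit on an interval of length $\ell$ in $[-3n^5,3n^5]$. This set has polynomial size. Define $W:\C^{\mathcal S}\to\cH$ by $Wz=\sum_{O\in\mathcal S}z_O\,\pi(O)\Omega$.

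\begin{lemma}\label{lem:span}
If $C_1$ is large enough, there is a constant $k$ such that, for every $|j|\le n^4$, some $z$ with $\|z\|\le n^k$ satisfies $\|U^j\psi-Wz\|\le Cn^{-10}$.
\end{lemma}

\begin{proof}
The vector $U^j\psi$ is within $n^{-10}$ of $\Ran\chi_{[0,E+2]}(H)$. By Proposition~\ref{prop:CT}, its component on $D_M>R$ has norm at most $Cn^{-10}$ for some $R=O(\log n)$. It is also within $n^{-10}$ of $\tau_{jt_0}(\tilde A)\Omega$. By the Lieb--Robinson bound and Proposition~\ref{prop:frame}(i), its component on configurations not contained in $[-2n^5,2n^5]$ therefore has norm at most $Cn^{-10}$.

The number of remaining configurations is at most $((4n^5+1)d^{R+1})^M$, which is polynomial. Each of them has the form $\alpha(O_1)\cdots\alpha(O_M)\Omega$, where $O_i$ is a contraction supported on at most $R+1$ consecutive sites. By Proposition~\ref{prop:frame}(i), each $\alpha(O_i)$ is within any prescribed inverse power of $n$ of a contraction on an interval of length $\ell$, if $C_1$ is large. We choose this power so that the total error is at most $n^{-10}$. Expanding each contraction into $d^{2\ell}$ matrix units, with coefficients of modulus at most one, gives $z$.
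\end{proof}

The columns of $W$ may be nearly dependent, so we regularize, as is customary in subspace methods \cite{ELN}. Set
\[
\delta=n^{-2k-20},\qquad Y=W(W^*W+\delta)^{-1/2},\qquad\Pi=YY^*.
\]
Then $\|Y\|\le1$, and
\[
\|(1-\Pi)W\|=\delta\,\|W(W^*W+\delta)^{-1}\|\le\sqrt\delta.
\]
Lemma~\ref{lem:span} gives $\|(1-\Pi)U^j\psi\|\le Cn^{-10}$ for $|j|\le n^4$. Since $\Pi U$ is a contraction, induction on $j\ge0$ yields
\[
\|U^j\psi-(\Pi U)^j\Pi\psi\|\le C(j+1)n^{-10}.
\]
Up to $Cn^{-6}$, the moment \eqref{eq:mom} thus equals
\begin{equation}\label{eq:matrix}
\big\langle Y^*A'_x\Omega,\,(Y^*UY)^j\,Y^*\tilde A\Omega\big\rangle.
\end{equation}
For negative $j$ we use $U^*$ in place of $U$.

The entries of $W^*W$, $W^*A'_x\Omega$ and $W^*\tilde A\Omega$ are expectations of boundedly many short operators. The entries of $W^*UW$ are $\omega(O^*\tau_{t_0}(O'))$ with $O,O'\in\mathcal S$, and are approximated by such expectations. All of them can be computed to any inverse polynomial accuracy. This accuracy suffices for \eqref{eq:matrix}, because $\delta^{-1}$, $|\mathcal S|$ and $j$ are polynomially bounded and $Y^*UY$ is a contraction. This proves the first assertion.

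For the second assertion, note that $\omega(A_x'^*\tau_t(A))=\langle A'_x\Omega,e^{itH}A\Omega\rangle$. Given $\varepsilon$, fix $E$ with $\|\chi_{[E-1,\infty)}(H)A\Omega\|\le\varepsilon/4$. Apply the first assertion to a piecewise linear approximation of $e^{it\lambda}$, cut off continuously on $[E-1,E]$. Its Lipschitz constant is $O(1+|t|)$.\qed

\appendix
\section{Construction of the automorphism}\label{app}

We prove Proposition~\ref{prop:frame}. As noted above, short-range entanglement of gapped chains is due to \cite{DFC}. The proof below supplies the estimates in the form that we use. It relies on the Gaussian filter of \cite{H07a} and on the use of Uhlmann's theorem to cut a chain, as in \cite{DB}.

We also use Matsui's theorem \cite{Mat} that a pure gapped ground state of a translation invariant finite range chain has the split property. This means that $\cH=\cH_-\otimes\cH_+$, with irreducible representations of $\cA_{(-\infty,0]}$ and $\cA_{(0,\infty)}$ on the two factors.

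A \emph{layer} is an automorphism $O\mapsto G^*OG$, where $G$ is a formal product of unitaries, called gates, on disjoint intervals. Its width is the maximal length of these intervals. A \emph{circuit of range $\rho$} is a finite composition of layers whose widths sum to at most $\rho$. Such a circuit and its inverse map $\cA_I$ into $\cA_{I^\rho}$.

\subsection{Approximate disentangling}

\begin{lemma}\label{lem:onecut}
There are unit vectors $\xi_\pm\in\cH_\pm$ and, for each $r\ge1$, a unitary $U\in\cA_{(-r,r]}$ with $\|U\Omega-\xi_-\otimes\xi_+\|\le Ce^{-cr}$.
\end{lemma}

\begin{proof}
On $\cH\otimes\cH$ let $\Psi=\Omega\otimes\Omega$ and $H_2=H\otimes1+1\otimes H$, and let $\Sigma$ exchange the two copies of $\cH_+$. Then $\kappa=\langle\Psi,\Sigma\Psi\rangle$ is the purity of the half-chain state, so $\kappa>0$. The operator $H_2'=\Sigma H_2\Sigma$ generates the dynamics of an interaction which differs from that of $H_2$ only on the bond $\{0,1\}$. By irreducibility, $H_2'-H_2$ is a local operator plus a constant.

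Let $g$ be the centered Gaussian density of variance $r$, and set $\Gamma=\int g(t)e^{-itH_2}e^{itH_2'}dt$. In this proof $\approx$ denotes equality up to $Ce^{-cr}$. The gap gives
\[
\Gamma\Sigma\Psi\approx\kappa\Psi,\qquad\Gamma^*\Psi\approx\kappa\Sigma\Psi.
\]
Let $O$ be a contraction in the first copy, supported outside $(-r,r]$. The Lieb--Robinson bound gives $[O,\Gamma]\approx0$. Therefore
\[
\kappa\langle\Psi,O\Psi\rangle\approx\langle\Psi,O\Gamma\Sigma\Psi\rangle\approx\langle\Gamma^*\Psi,O\Sigma\Psi\rangle\approx\kappa\langle\Sigma\Psi,O\Sigma\Psi\rangle.
\]
So, outside $(-r,r]$, the state $\omega$ is exponentially close in norm to the product of its two half-chain restrictions. The same holds around every other bond. By the Kaplansky density theorem it extends to the weak closures of the algebras.

Let $\xi_-\otimes\xi_+$ be a term in the Schmidt decomposition of $\Omega$, with coefficient $\lambda>0$. For a contraction $O\in\cA_{(2r,\infty)}$, we get
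\[
\lambda^2\langle\xi_+,O\xi_+\rangle=\big\langle\Omega,(|\xi_-\rangle\langle\xi_-|\otimes O)\Omega\big\rangle\approx\lambda^2\omega(O),
\]
and similarly on the left. Thus $\xi_-\otimes\xi_+$ and $\Omega$ have exponentially close restrictions to the complement of $(-2r,2r]$. Both are purifications with the same finite-dimensional purifying factor, namely the spins in $(-2r,2r]$. Uhlmann's theorem gives the unitary, and we rename $r$.
\end{proof}

\begin{lemma}\label{lem:approx}
For every $R\ge4$ there is a circuit $u$ of range $R$ with $\sup_x\omega(u(\cN_x))\le Ce^{-cR}$.
\end{lemma}

\begin{proof}
Let $r=\lfloor R/4\rfloor$. The first layer consists of the translates $U_a$, $a\in2r\Z$, of the unitary from Lemma~\ref{lem:onecut}. The resulting density matrix $\rho_B$ on $B=(a,a+2r]$ is that of $\phi=U_aU_{a+2r}\Omega$.

This vector is within $Ce^{-cr}$ of a product vector across each end of $B$. Hence $\phi\otimes\phi$ is invariant, up to $Ce^{-cr}$, under the exchanges of the half-chains $(a,\infty)$ and $(a+2r,\infty)$. Their product is the exchange of $B$, so $\Tr\rho_B^2\ge1-Ce^{-cr}$. The second layer rotates the top eigenvector of each $\rho_B$ to $\vac$.
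\end{proof}

\subsection{Correcting a circuit by gates close to the identity}

\begin{lemma}\label{lem:near}
Let $\varphi=\sigma\circ v$ for a circuit $v$ of integer range $\rho\ge1$, and suppose that $\sup_x\varphi(\cN_x)\le\delta$. There is a circuit $w$ with two layers of width $6\rho$ such that $\varphi\circ w=\sigma$ and every gate satisfies $\|G-1\|\le C\sqrt{\rho\delta}$.
\end{lemma}

\begin{proof}
Let $\phi$ be the GNS vector of $\varphi$. For an interval $I$, the projection $P_I=v^{-1}(1-Q_{I^\rho})\in\cA_{I^{2\rho}}$ satisfies
\begin{equation}\label{eq:P}
P_I\phi=\phi,\qquad P_IOP_I=\varphi(O)P_I\quad\text{for }O\in\cA_I.
\end{equation}

Fix a bond $\{a,a+1\}$, and let $I=(a-\rho,a+\rho]$. Delete from $v$ all gates which contain this bond, obtaining $v'$. The automorphism $v^{-1}\circ v'$ fixes the observables outside $I$, so it is implemented by a unitary $A\in\cA_I$. The state of $A\phi$ is $\sigma\circ v'$, which is a product across the bond.

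Apply \eqref{eq:P} to the left half of $v'$ and the interval $I_-=(a-\rho,a]$. It shows that the state on $(a-3\rho,a]$ is a mixture of vectors which all have the same marginal on $I_-$. In at least one of them, $(a-3\rho,a-\rho]$ is empty with probability at least $1-2\rho\delta$. So the marginal on $I_-$ has an eigenvalue at least $1-2\rho\delta$. The same holds on the right. Multiplying $A$ by unitaries on the two halves of $I$, we can arrange that $A\phi$ is still a product across the bond and $\|Q_IA\phi\|^2\le4\rho\delta$.

We also have $\|Q_I\phi\|^2\le2\rho\delta$, and $(1-Q_I)A(1-Q_I)$ is a multiple of $1-Q_I$. It follows that $\dist(A\phi,\C\phi)\le C\sqrt{\rho\delta}$. Adjust the phase of $A$ so that $\varphi(A)=\cos\vartheta$ with $0\le\vartheta\le\pi/2$. Then $\vartheta\le C\sqrt{\rho\delta}$.

If $\vartheta=0$, set $G_a=1$. Otherwise, by \eqref{eq:P}, the operator $Z=(1-P_I)AP_I/\sin\vartheta$ satisfies $Z^*Z=P_I$ and $P_IZ=0$. The unitary
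\[
G_a=e^{\vartheta(Z-Z^*)}\in\cA_{(a-3\rho,a+3\rho]}
\]
therefore obeys $G_aP_I=AP_I$ and $\|G_a-1\|\le\vartheta$. In both cases $G_a\phi=A\phi$ is a product across the bond.

The first layer of $w$ consists of the $G_a$ with $a\in6\rho\Z$. It turns $\varphi$ into a product of pure states on the blocks $(a,a+6\rho]$. Each of these is within $C\sqrt{\rho\delta}$ of $\vac$, up to a phase. The second layer rotates them to $\vac$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:frame}}

Let $R_k=4\cdot25^k$. Let $u_k$ be the circuit of Lemma~\ref{lem:approx} with $R=R_k$, and set $\sigma_k=\sigma\circ u_k^{-1}$. Comparing $\omega\circ u_k$ with the pure state $\sigma$ on $I^{R_k}$ gives
\begin{equation}\label{eq:close}
\|(\omega-\sigma_k)|_{\cA_I}\|\le C\sqrt{|I|+R_k}\,e^{-cR_k}.
\end{equation}

We construct circuits $\alpha_k$ of range $25R_k$ with $\sigma_k\circ\alpha_k=\sigma$, starting from $\alpha_0=u_0$. Given $\alpha_k$, the state $\varphi=\sigma_{k+1}\circ\alpha_k$ is obtained from $\sigma$ by a circuit of range $2R_{k+1}$. Since $\sigma_k(\alpha_k(\cN_x))=0$, the bound \eqref{eq:close} gives $\varphi(\cN_x)\le Ce^{-cR_k}$. Lemma~\ref{lem:near} provides a circuit $w_{k+1}$ of range $24R_{k+1}$, with gates within $Ce^{-cR_k}$ of the identity, such that $\varphi\circ w_{k+1}=\sigma$. We set $\alpha_{k+1}=\alpha_k\circ w_{k+1}$, which has range $25R_{k+1}$.

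For $A\in\cA_I$, only the gates meeting $I^{50R_{k+1}}$ contribute to $\alpha_{k+1}^{\pm1}(A)-\alpha_k^{\pm1}(A)$. Hence
\[
\|\alpha_{k+1}^{\pm1}(A)-\alpha_k^{\pm1}(A)\|\le C|I|e^{-cR_k}\|A\|.
\]
So $\alpha_k$ and $\alpha_k^{-1}$ converge pointwise to an automorphism $\alpha$ and its inverse. Since $\alpha_k^{\pm1}(A)\in\cA_{I^{25R_k}}$ and the $R_k$ grow geometrically, (i) follows. By \eqref{eq:close}, $\omega\circ\alpha=\sigma$.

For (ii), note that in each layer only the gates crossing the boundary of $I$ can change $S_I$, and there are at most two of them. Let $G$ be such a gate, and let $X$ be the part of its support in $I$. The gate leaves $S_{I\setminus X}$ unchanged. By the Alicki--Fannes--Winter inequality \cite{Win}, it changes the conditional entropy $S_I-S_{I\setminus X}$ by at most $C|X|\sqrt{\|G-1\|}$. Thus $u_0$ changes $S_I$ by at most $C$, and $w_{k+1}$ changes it by at most $CR_{k+1}e^{-cR_k}$. These bounds are summable, uniformly in $I$ and in the state.\qed

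\begin{thebibliography}{99}

\bibitem{AFS} H. Abdul-Rahman, C. Fischbacher and G. Stolz, \emph{Entanglement bounds in the XXZ quantum spin chain}, Ann. Henri Poincar\'e 21 (2020).

\bibitem{ALVV} I. Arad, Z. Landau, U. Vazirani and T. Vidick, \emph{Rigorous RG algorithms and area laws for low energy eigenstates in 1D}, Comm. Math. Phys. 356 (2017), arXiv:1602.08828.

\bibitem{Ara} H. Araki, \emph{Gibbs states of a one dimensional quantum lattice}, Comm. Math. Phys. 14 (1969).

\bibitem{BW} V. Beaud and S. Warzel, \emph{Bounds on the entanglement entropy of droplet states in the XXZ spin chain}, J. Math. Phys. 59 (2018).

\bibitem{BC} F. G. S. L. Brand\~ao and M. Cramer, \emph{Entanglement area law from specific heat capacity}, Phys. Rev. B 92 (2015), arXiv:1409.5946.

\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

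\bibitem{DB} A. M. Dalzell and F. G. S. L. Brand\~ao, \emph{Locally accurate MPS approximations for ground states of one-dimensional gapped local Hamiltonians}, Quantum 3 (2019), arXiv:1903.10241.

\bibitem{DFC} W. De Roeck, M. Fraas and B. de O. Carvalho, \emph{Pure gapped ground states of spin chains are short-range entangled}, arXiv:2511.14699.

\bibitem{EO} J. Eisert and T. J. Osborne, \emph{General entanglement scaling laws from time evolution}, Phys. Rev. Lett. 97 (2006).

\bibitem{EKS} A. Elgart, A. Klein and G. Stolz, \emph{Many-body localization in the droplet spectrum of the random XXZ quantum spin chain}, J. Funct. Anal. 275 (2018).

\bibitem{ELN} E. N. Epperly, L. Lin and Y. Nakatsukasa, \emph{A theory of quantum subspace diagonalization}, SIAM J. Matrix Anal. Appl. 43 (2022).

\bibitem{GA} S. J. Garratt and D. A. Abanin, \emph{Quantum matter is weakly entangled at low energies}, arXiv:2604.14143.

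\bibitem{Hae} J. Haegeman, S. Michalakis, B. Nachtergaele, T. J. Osborne, N. Schuch and F. Verstraete, \emph{Elementary excitations in gapped quantum spin systems}, Phys. Rev. Lett. 111 (2013).

\bibitem{H07a} M. B. Hastings, \emph{An area law for one-dimensional quantum systems}, J. Stat. Mech. (2007), P08024.

\bibitem{H07b} M. B. Hastings, \emph{Entropy and entanglement in quantum ground states}, Phys. Rev. B 76 (2007).

\bibitem{Kna} S. Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets}, J. Stat. Phys. 52 (1988).

\bibitem{LVV} Z. Landau, U. Vazirani and T. Vidick, \emph{A polynomial time algorithm for the ground state of one-dimensional gapped local Hamiltonians}, Nature Physics 11 (2015).

\bibitem{Mas} L. Masanes, \emph{Area law for the entropy of low-energy states}, Phys. Rev. A 80 (2009).

\bibitem{Mat} T. Matsui, \emph{Boundedness of entanglement entropy and split property of quantum spin chains}, Rev. Math. Phys. 25 (2013).

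\bibitem{MSVC} A. Moln\'ar, N. Schuch, F. Verstraete and J. I. Cirac, \emph{Approximating Gibbs states of local Hamiltonians efficiently with projected entangled pair states}, Phys. Rev. B 91 (2015).

\bibitem{OAI} OpenAI, \emph{The periodic spin-one Haldane gap}, preprint (2026), github.com/openai/math.

\bibitem{Osb} T. J. Osborne, \emph{Efficient approximation of the dynamics of one-dimensional quantum spin systems}, Phys. Rev. Lett. 97 (2006).

\bibitem{Tas} H. Tasaki, \emph{On the uniqueness of translation-invariant ground states of the $S=1$ Heisenberg and $J$--$D$ antiferromagnetic chains}, arXiv:2610.34330.

\bibitem{Teu} Teufel et al., \emph{Local determination of low-energy states and gap stability in quantum spin chains}, arXiv:2612.37712.

\bibitem{Win} A. Winter, \emph{Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints}, Comm. Math. Phys. 347 (2016).

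\end{thebibliography}

\end{document}
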